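\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathfrak F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\FUSF}{\mathsf{FUSF}}
\newcommand{\WUSF}{\mathsf{WUSF}}
\newcommand{\FMSF}{\mathsf{FMSF}}
\newcommand{\WMSF}{\mathsf{WMSF}}
\newcommand{\HD}{\mathbf{HD}}
\DeclareMathOperator{\past}{past}
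\DeclareMathOperator{\Tr}{Tr}

\title{Hyperbolic and Parabolic Graphs Without Planarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the dichotomy between hyperbolic and parabolic planar graphs needs only the absence of an infinite clique minor. For a unimodular random graph of finite expected degree with no such minor, invariant amenability is equivalent to the Liouville property, to the absence of non-constant harmonic Dirichlet functions, to connectivity of the wired uniform spanning forest, and to uniqueness of the infinite percolation cluster. We also prove that every transient graph of bounded degree either carries a non-constant harmonic Dirichlet function or contains arbitrarily fat infinite clique minors. It follows that Benjamini--Schramm limits of bounded degree graphs with an excluded fat minor are recurrent.
\end{abstract}

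\maketitle

\section{Introduction}

A transient graph may have no interesting harmonic functions, as the lattice $\Z^3$ shows. In the plane this does not happen. Benjamini and Schramm \cite{BS96a,BS96b}, following work of He and Schramm \cite{HS} on circle packing, proved that an infinite planar graph of bounded degree is either
\begin{quote}
\textbf{parabolic:} it is recurrent, and all its bounded harmonic functions are constant,
\end{quote}
or else
\begin{quote}
\textbf{hyperbolic:} it is transient, and has non-constant bounded harmonic functions of finite Dirichlet energy.
\end{quote}
Angel, Hutchcroft, Nachmias and Ray \cite{AHNR} obtained a dichotomy of this kind for unimodular random planar maps of finite expected degree. They showed that amenability, harmonic functions, spanning forests and percolation all detect the same two types.

These theorems are proved by drawing the graph on a surface, and then using circle packings, square tilings, duality or Euler's formula. Yet most of their conclusions make sense for every graph. It is natural to ask what planarity is really needed for. We show that it is needed only to exclude one minor, the countably infinite complete graph $K_\infty$.

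\begin{thm*}[The Dichotomy Theorem, informally]
An infinite graph with no $K_\infty$ minor is either hyperbolic or parabolic, provided that it has bounded degrees or is unimodular with finite expected degree.
\end{thm*}

The hypothesis holds in every proper minor-closed class of graphs, and also for many graphs that contain every finite graph as a minor. Our proofs use no embedding and no structure theory of graph minors. They build a $K_\infty$ minor directly out of any failure of the dichotomy.

\subsection{The Dichotomy Theorem}

Definitions are collected in Section~\ref{sec:background}.

\begin{mainthm}[The Dichotomy Theorem]\label{thm:main}
Let $(G,\rho)$ be an infinite, ergodic, unimodular random rooted graph with $\E[\deg(\rho)]<\infty$. Suppose that $G$ almost surely has no $K_\infty$ minor. Then the following are equivalent.
\begin{enumerate}[nosep]
\item\label{iAmen} $(G,\rho)$ is invariantly amenable.
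\item\label{iRec} The network obtained by giving each edge $uv$ of $G$ the conductance $1/\max\{\deg(u),\deg(v)\}$ is almost surely recurrent.
\item\label{iLiou} Almost surely, every bounded harmonic function on $G$ is constant.
\item\label{iDir} Almost surely, every harmonic function of finite energy on $G$ is constant.
\item\label{iUSF} $\FUSF_G=\WUSF_G$ almost surely.
\item\label{iConn} The wired uniform spanning forest of $G$ is almost surely connected.
\item\label{iInt} $G$ almost surely has the intersection property.
\item\label{iPerc} For each $p\in[0,1]$, Bernoulli$(p)$ bond percolation on $G$ almost surely has at most one infinite cluster.
\item\label{iMSF} $\FMSF_G=\WMSF_G$ almost surely.
\item\label{iCost} For each $\eps>0$ there is a connected spanning percolation $\omega$ on $(G,\rho)$ with $\E[\deg_\omega(\rho)]\le 2+\eps$.
\end{enumerate}
If for some fixed $t$ the graph $G$ almost surely has no $K_t$ minor, then these are also equivalent to the following.
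\begin{enumerate}[nosep,start=11]
\item\label{iBS} $(G,\rho)$ is a Benjamini--Schramm limit of finite graphs with no $K_t$ minor.
\end{enumerate}
\end{mainthm}

We call $(G,\rho)$ \textbf{parabolic} when these conditions hold and \textbf{hyperbolic} when they fail. In the hyperbolic case $p_c<p_u$, by the failure of \eqref{iMSF} and \cite[Section 5.4]{AHNR}. For a simply connected map, the expected degree of the free uniform spanning forest is $2-\mathbb K/\pi$, where $\mathbb K$ is the average curvature \cite[Section 5.2]{AHNR}. Thus \eqref{iUSF} takes the place of the condition $\mathbb K=0$.

Some hypothesis on minors is needed, since $\Z^5$ satisfies \eqref{iAmen} but not \eqref{iConn}. The moment assumption is needed even in the plane: an example in \cite[Section 5.2]{AHNR} satisfies \eqref{iDir} but not \eqref{iLiou}. The planar theorem of \cite{AHNR} also has items about vertex extremal length and about arbitrary subtrees and bounded degree subgraphs. We do not obtain these when the degrees are unbounded; item \eqref{iRec} is our substitute for them.

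\subsection{Deterministic graphs}

For bounded degrees we do not need unimodularity, and it is enough to exclude \emph{fat} minors. Roughly speaking, a minor is $k$-fat if the pieces of its model are at distance at least $k$ from each other. Excluding fat minors is a much weaker condition than excluding minors. For instance, $\Z^2\times K_2$ has a $K_\infty$ minor, but has no $k$-fat $K_5$ minor when $k$ is large.

\begin{mainthm}\label{thm:bounded}
Let $G$ be an infinite graph of bounded degree that, for some $k$, has no $k$-fat $K_\infty$ minor. Then exactly one of the following holds.
\begin{enumerate}[nosep,label=\textup{(\roman*)}]
\item $G$ is recurrent, and so has the Liouville and intersection properties.
\item $G$ is transient, and its harmonic functions of finite energy form a space of infinite dimension. In particular $G$ is not Liouville, $\FUSF_G\ne\WUSF_G$, and $G$ does not have the intersection property.
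\end{enumerate}
The same is true of every infinite graph of bounded degree that admits a Lipschitz map with fibres of bounded size into such a graph.
\end{mainthm}

This contains the dichotomy of \cite{BS96a} for planar and almost planar graphs. It also has a consequence for groups. Georgakopoulos and Papasoglu \cite{GP} conjectured that a Cayley graph is either quasi-isometric to a planar graph or has arbitrarily fat $K_t$ minors for every $t$. MacManus \cite{Mac} proved this for finitely presented groups. Recall that an infinite recurrent group is virtually $\Z$ or $\Z^2$ (Varopoulos; see \cite[Chapter 6]{LP}), and that the first $\ell^2$-Betti number vanishes exactly when all harmonic functions of finite energy are constant. Theorem~\ref{thm:bounded} therefore gives the following, with no assumption on presentations.

\begin{corollary}
Let $\Gamma$ be an infinite, finitely generated group whose first $\ell^2$-Betti number is zero, such as an amenable group. Unless $\Gamma$ is virtually $\Z$ or $\Z^2$, its Cayley graphs have $k$-fat $K_\infty$ minors for every $k$.
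\end{corollary}

Benjamini, Curien and Georgakopoulos \cite{BCG} proved that the Liouville and intersection properties are equivalent for planar graphs, with no bound on the degrees. The next theorem determines exactly how far this extends.

\begin{mainthm}\label{thm:characterisation}
A graph $G$ has no $K_\infty$ minor if and only if the Liouville and intersection properties are equivalent for every network on an infinite connected subgraph of $G$.
\end{mainthm}

\subsection{Recurrence of limits of finite graphs}

Benjamini and Schramm \cite{BS01} proved that limits of finite planar graphs of bounded degree are recurrent, and conjectured the same for any excluded minor. Lee \cite{Lee} proved this conjecture, even allowing the degree of the root to have an exponential tail. For bounded degrees we extend these results to fat minors.

\begin{mainthm}\label{thm:limits}
Fix $D$, $k$ and $t$. Every Benjamini--Schramm limit of finite graphs with degrees at most $D$ and no $k$-fat $K_t$ minor is almost surely recurrent.
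\end{mainthm}

\subsection{Earlier work and the structure of the proof}

Theorem~\ref{thm:main} follows from the two chains of implications
\[
\eqref{iAmen}\overset{*}{\Rightarrow}\eqref{iConn}\Leftrightarrow\eqref{iInt}\Rightarrow\eqref{iLiou}\Rightarrow\eqref{iDir}\overset{*}{\Rightarrow}\eqref{iRec}\Rightarrow\eqref{iAmen},
\qquad
\eqref{iAmen}\Rightarrow\eqref{iPerc}\Rightarrow\eqref{iMSF}\Rightarrow\eqref{iCost}\Rightarrow\eqref{iUSF}\Leftrightarrow\eqref{iDir}.
\]
The two starred implications are the new ones, and are the only ones that use the hypothesis on minors. The others are known for all unimodular random graphs of finite expected degree, and the equivalence with \eqref{iBS} is a standard use of separators. In \cite{AHNR} a central step is the connectivity of the free uniform spanning forest. That route is not available here, because the forest can be disconnected on the product of a tree with a finite graph \cite{PT}.

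There is substantial earlier work on soficity and treeability, which we neither use nor extend. For planar graphs see \cite{Tim,CGMT,Ish}. Sol\'e-Pi \cite{SP} proved that one-ended unimodular graphs with an excluded finite minor are sofic, and Esperet, Giocanti and Legrand-Duchesne \cite{EGL} described the quasi-transitive graphs with no $K_\infty$ minor. Where treeability is known, it gives another proof that \eqref{iDir} implies \eqref{iAmen}, by \cite{Gab02}. Lee's theorem shows that \eqref{iAmen} implies \eqref{iConn} when a finite minor is excluded and the degree has an exponential tail. We know of no earlier proof of Theorem~\ref{thm:bounded} or Theorem~\ref{thm:characterisation}, even for a general excluded finite minor.

The main idea is to use independent random paths both as the branch sets of a minor and as obstacles. If finitely many of the paths can separate two others, then the probability of being connected to a fixed vertex in their complement is a function with a non-constant limit at infinity. If they cannot, then the paths can be linked in pairs to form a $K_\infty$ minor. Section~\ref{sec:paths} proves this alternative and Section~\ref{sec:harmonic} applies it. Section~\ref{sec:forests} uses the trees of the wired forest as obstacles instead.

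Several ingredients have precedents. Independent walks serve as barriers in the planar argument of \cite{BCG}, and flows are used to find harmonic functions on planar graphs in \cite{CG}. Finite minors are built from random walks in \cite{KR}, and from flows of small $\ell^2$ congestion in \cite{BLR}. Section~\ref{sec:forests} combines the argument of Burton and Keane \cite{BK} with Hutchcroft's update tolerance \cite{H16}, and uses Gaboriau's dimension arguments \cite{Gab02,Gab05}.

\section{Background}\label{sec:background}

\subsection{Minors}

Unless we say otherwise, graphs are connected and locally finite. They may have multiple edges but have no loops. We write $G-A$ for the graph obtained by deleting a set $A$ of vertices, and we often identify a path or a tree with its vertex set.

Let $t\in\{2,3,\ldots,\infty\}$. A graph has a \textbf{$K_t$ minor} if it contains $t$ disjoint connected sets of vertices, any two of which are joined by an edge. Following \cite{GP}, it has a \textbf{$k$-fat $K_t$ minor} if it contains $t$ connected sets $B_i$ and, for each pair $\{i,j\}$, a finite path $P_{ij}$ from $B_i$ to $B_j$, such that any two of these sets and paths are at distance at least $k$, except for pairs of the form $B_i,P_{ij}$. Passing to a subpath, we can arrange that the interior of $P_{ij}$ avoids $B_i\cup B_j$. Adding this interior to $B_i$ for $i<j$ shows that a $k$-fat $K_t$ minor with $k\ge1$ gives a $K_t$ minor.

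\subsection{Networks}

A \textbf{network} is a graph $G=(V,E)$ with conductances $c:E\to(0,\infty)$. We put $c(v)=\sum_{e\ni v}c(e)$. A graph is regarded as a network with $c\equiv1$. For an oriented edge $e$ from $e^-$ to $e^+$ and $f:V\to\R$, put $df(e)=f(e^+)-f(e^-)$. The \textbf{energy} of $f$ is
\[
\cE(f)=\sum_{e\in E}c(e)\,df(e)^2 .
\]
We write $\HD$ for the space of harmonic functions of finite energy. On a transient network, every function of finite energy has a \textbf{Royden decomposition} $f=f_0+h$. Here $h\in\HD$, and $f_0$ is a limit of finitely supported functions in the norm $(g(o)^2+\cE(g))^{1/2}$, where $o$ is any fixed vertex \cite[Chapter 9]{LP}.

A network is \textbf{Liouville} if all its bounded harmonic functions are constant. Equivalently, each bounded shift-invariant function of the random walk is almost surely equal to a constant that does not depend on the starting point. An infinite network has the \textbf{intersection property} if the traces of two independent random walks, started anywhere, almost surely have infinitely many vertices in common.

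The laws of the free and wired uniform spanning forests are denoted $\FUSF_G$ and $\WUSF_G$, and those of the minimal spanning forests $\FMSF_G$ and $\WMSF_G$. See \cite[Chapters 10 and 11]{LP} for their definitions. We use the following known results.

\begin{thm}[\cite{BLPS,LPS,LP}]\label{thm:knowndet}
The following hold for every infinite network, with unit conductances in \textup{(d)} and \textup{(e)}.
\begin{enumerate}[nosep,label=\textup{(\alph*)}]
\item Recurrence implies the intersection property, which implies the Liouville property, which implies that $\HD$ contains only the constants.
\item The wired uniform spanning forest is almost surely connected if and only if the intersection property holds.
\item $\FUSF_G=\WUSF_G$ if and only if $\HD$ contains only the constants.
\item $\FMSF_G=\WMSF_G$ if and only if, for almost every $p$, Bernoulli$(p)$ bond percolation almost surely has at most one infinite cluster.
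\item For every $\eps>0$, the union of the free minimal spanning forest with an independent Bernoulli$(\eps)$ bond percolation is almost surely connected.
\end{enumerate}
\end{thm}

\subsection{Unimodularity and amenability}

A random rooted graph $(G,\rho)$, possibly with marks, is \textbf{unimodular} if it satisfies the \textbf{mass transport principle}
\[
\E\sum_{v}f(G,\rho,v)=\E\sum_v f(G,v,\rho)
\]
for every non-negative Borel function $f$ of doubly rooted graphs. It is \textbf{ergodic} if every event that does not depend on the position of the root has probability $0$ or $1$. A \textbf{percolation} is a random subgraph $\omega$ such that $(G,\rho,\omega)$ is unimodular. Adding random marks by a rule that does not refer to the root preserves unimodularity \cite[Section 2.2]{AHNR}. A \textbf{Benjamini--Schramm limit} is a limit in law, in the local topology, of finite graphs with uniformly random roots. Such limits are unimodular.

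When $\E[\deg(\rho)]<\infty$, we call $(G,\rho)$ \textbf{invariantly amenable} if for every $\eps>0$ there is a percolation $\omega$ with finite clusters such that $\E[\deg(\rho)-\deg_\omega(\rho)]\le\eps$. This is equivalent to hyperfiniteness \cite[Section 3]{AHNR}. The facts below are recalled, with references, in \cite[Sections 3 and 5]{AHNR}.

\begin{thm}[\cite{AL,BLS,AHNR16,H16,H18,AHNR}]\label{thm:knownuni}
Let $(G,\rho)$ be an infinite unimodular random rooted graph with $\E[\deg(\rho)]<\infty$.
\begin{enumerate}[nosep,label=\textup{(\alph*)}]
\item If $(G,\rho)$ is invariantly amenable, then almost surely each cluster of any given percolation has at most two ends. Moreover, items \eqref{iUSF} and \eqref{iPerc} of Theorem~\ref{thm:main} hold.
\item If $(G,\rho)$ is ergodic and not invariantly amenable, then $G$ almost surely has an infinite subgraph with positive Cheeger constant whose vertices have bounded degree in $G$.
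\item Almost surely, either $G$ has the intersection property or its wired uniform spanning forest has infinitely many trees. If $G$ is transient, every tree of this forest almost surely has one end.
\item The expected degree of $\rho$ is $2$ in both the wired uniform and the wired minimal spanning forests.
\end{enumerate}
\end{thm}

\section{Cliques from random paths}\label{sec:paths}

Fix a graph $G$ and an integer $r\ge0$. A \textbf{transient path} is an infinite sequence of vertices, with consecutive terms adjacent, in which each vertex appears finitely often. Let $\gamma,\gamma_1,\gamma_2,\ldots$ be independent and identically distributed transient paths.

For a finite set $F\subset V$ and $n\ge0$, the \textbf{obstacle} $O(F,n)$ is the set of vertices within distance $r$ of $F\cup\gamma_1\cup\dots\cup\gamma_n$. It is independent of $\gamma$. For a vertex $x$ and a deterministic transient path $w$, define
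\[
\Phi_{F,n,x}(w)=\P\bigl(w(m)\text{ and }x\text{ lie in the same component of }G-O(F,n)\text{ for all large }m\bigr).
\]
The event is understood to fail when $x\in O(F,n)$.

\begin{prop}\label{prop:clique}
Suppose that the following hold.
\begin{enumerate}[nosep,label=\textup{(\Alph*)}]
\item Almost surely, only finitely many vertices of $\gamma$ are within distance $r$ of $\gamma_1$.
\item For every $F$, $n$ and $x$, the random variable $\Phi_{F,n,x}(\gamma)$ is almost surely constant.
\end{enumerate}
Then $G$ has an $(r+1)$-fat $K_\infty$ minor.
\end{prop}

\begin{proof}
Fix $F$ and $n$, and write $O=O(F,n)$. Let $p_x$ be the constant value of $\Phi_{F,n,x}(\gamma)$. Since $V$ is countable, almost surely $\Phi_{F,n,x}(\gamma)=p_x$ for all $x$ at once.

By (A), the path $\gamma$ almost surely visits $O$ only finitely many times. If it avoids $O$ from time $m$ on, then it stays in the component of $\gamma(m)$ in $G-O$. Hence, almost surely,
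\[
p_{\gamma(m)}\ \ge\ \P\bigl(\gamma(m')\notin O\text{ for all }m'\ge m\bigm|\gamma\bigr)\xrightarrow[m\to\infty]{}1 .
\]
It follows that $\sup_x p_x=1$. Let $\gamma'$ be a further independent copy of $\gamma$. With probability at least $2p_x-1$, both $\gamma$ and $\gamma'$ eventually stay in the component of $x$ in $G-O$. Taking the supremum over $x$, they almost surely end up in the same component of $G-O$.

By exchangeability and countability, we may now fix a realisation of $\gamma_1,\gamma_2,\ldots$ with two properties. First, the conclusion of (A) holds for every ordered pair of these paths. Second, for all $i\ne j$, all finite sets $J$ of indices not containing $i$ or $j$, and all finite $F\subset V$, the paths $\gamma_i$ and $\gamma_j$ end up in the same component of the complement of the $r$-neighbourhood of $F\cup\bigcup_{l\in J}\gamma_l$.

We build the minor inductively, taking each $B_i$ to be a tail of $\gamma_i$. Suppose that $B_i$ and $P_{ij}$ have been chosen for all $i,j<n$. By the first property, some tail $B_n$ of $\gamma_n$ is at distance greater than $r$ from $\gamma_1,\ldots,\gamma_{n-1}$ and from the finitely many finite paths $P_{ij}$. Next, for $i=1,\ldots,n-1$ in turn, apply the second property to $\gamma_i$ and $\gamma_n$. Take $J=\{1,\ldots,n-1\}\setminus\{i\}$, and let $F$ be the union of all connecting paths chosen so far. This gives a finite path $P_{in}$ from $B_i$ to $B_n$ at distance greater than $r$ from those connecting paths and from each $B_l$ with $l\in J$.

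Every set or path is thus at distance greater than $r$ from each earlier one that it is required to avoid. Together they form an $(r+1)$-fat $K_\infty$ minor.
\end{proof}

\section{Harmonic functions}\label{sec:harmonic}

\subsection{Functions of finite energy}

We first find a random path that is spread out, and on which functions of finite energy have constant limits.

\begin{lem}\label{lem:ray}
Let $(G,c)$ be a transient network with $\sup_v c(v)<\infty$ for which $\HD$ has finite dimension. Then there is a random infinite self-avoiding path $\gamma$ such that $\sum_v\P(v\in\gamma)^2<\infty$ and, for every bounded function $f$ of finite energy, $f(\gamma(m))$ converges almost surely to a constant.
\end{lem}

\begin{proof}
Let $i$ be the unit current flow from a vertex $o$ to infinity, so that $R=\sum_e i(e)^2/c(e)$ is finite. Start a path $\gamma$ at $o$, and let it leave each vertex along an edge chosen with probability proportional to the positive outgoing current. The voltage strictly decreases along $\gamma$, so it is self-avoiding, and conservation of current shows that it never stops. By induction on the number of steps, it crosses each edge $e$ with probability at most $|i(e)|$. By Cauchy--Schwarz,
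\begin{equation}\label{eq:l2}
\sum_v\P(v\in\gamma)^2\le\sum_v\Bigl(\sum_{e\ni v}|i(e)|\Bigr)^2\le\sum_v c(v)\sum_{e\ni v}\frac{i(e)^2}{c(e)}\le 2R\sup_v c(v).
\end{equation}
For $f$ of finite energy, Cauchy--Schwarz also gives
\[
\E\sum_{m\ge0}\bigl|f(\gamma(m+1))-f(\gamma(m))\bigr|\le\sum_e|i(e)|\,|df(e)|\le\sqrt{R\,\cE(f)} .
\]
Hence $f(\gamma(\infty)):=\lim_m f(\gamma(m))$ exists almost surely. Moreover, $f\mapsto f(\gamma(\infty))$ is a continuous linear map from the norm $(f(o)^2+\cE(f))^{1/2}$ to $L^1$. It vanishes on finitely supported functions. By the Royden decomposition, its image is the image of $\HD$, and so has finite dimension.

The bounded functions of finite energy form an algebra. Their limits therefore form an algebra of random variables of finite dimension. Each element of this algebra takes finitely many values, because its powers are linearly dependent. Hence there is an event of positive probability on which every element of a basis is constant. Condition $\gamma$ on this event. The probabilities $\P(v\in\gamma)$ increase by at most a constant factor, so their squares remain summable by \eqref{eq:l2}.
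\end{proof}

\begin{lem}\label{lem:obstacle}
Let $(G,c)$ be a network with $\sup_v c(v)<\infty$ whose balls of radius $r$ have bounded size. Let $\gamma$ be a random transient path with $\sum_v\P(v\in\gamma)^2<\infty$. Suppose that for every bounded $f$ of finite energy there is a constant that is almost surely a limit point of $f(\gamma(m))$. Then $G$ has an $(r+1)$-fat $K_\infty$ minor.
\end{lem}

\begin{proof}
We check the hypotheses of Proposition~\ref{prop:clique}. Put $a(v)=\P(v\in\gamma)$, and let $a_r(v)$ be the sum of $a$ over the ball of radius $r$ around $v$. Both functions are in $\ell^2(V)$. The expected number of vertices of $\gamma$ within distance $r$ of $\gamma_1$ is at most $\sum_v a(v)a_r(v)<\infty$, which gives (A).

Fix $F$, $n$ and $x$, and write $O=O(F,n)$ and $q(v)=\P(v\in O)$. Outside a finite set we have $q\le na_r$, so $q\in\ell^2(V)$. Define
\[
f(v)=\P(v\text{ and }x\text{ lie in the same component of }G-O).
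\]
Two adjacent vertices outside $O$ lie in the same component of $G-O$. Hence $|f(u)-f(v)|\le q(u)+q(v)$ whenever $u$ and $v$ are adjacent, and
\[
\cE(f)\le 2\sum_v c(v)\,q(v)^2<\infty .
\]
By (A), the path $\gamma$ eventually avoids $O$, so the indicator that $\gamma(m)$ and $x$ lie in the same component of $G-O$ is eventually constant. Since $O$ is independent of $\gamma$, bounded convergence gives $f(\gamma(m))\to\Phi_{F,n,x}(\gamma)$ almost surely. By hypothesis this limit is almost surely constant, which gives (B).
\end{proof}

Taking $r=0$ in these two lemmas gives the form that we need for Theorem~\ref{thm:main}. It involves no bound on the degrees.

\begin{corollary}\label{cor:dirichlet}
If a transient network has $\sup_v c(v)<\infty$ and no $K_\infty$ minor, then $\HD$ has infinite dimension.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
By Theorem~\ref{thm:knowndet}, it suffices to show that transience forces $\HD$ to have infinite dimension. We prove the more general final assertion. Let $G$ and $H$ have bounded degrees, and let $\phi:V(G)\to V(H)$ be $L$-Lipschitz with fibres of bounded size. Suppose that $G$ is transient and that its space $\HD$ has finite dimension. We show that $H$ has a $k$-fat $K_\infty$ minor for every $k$.

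Let $\gamma$ be the path in $G$ given by Lemma~\ref{lem:ray}. Join the successive vertices $\phi(\gamma(m))$ by geodesics, chosen by a fixed rule, to obtain a path $\gamma'$ in $H$. The relation $d_H(\phi(v),w)\le L$ relates each $v$ to boundedly many $w$, and each $w$ to boundedly many $v$. Hence $\gamma'$ is a transient path and $\sum_w\P(w\in\gamma')^2<\infty$. For the same reason, if $f$ is bounded and has finite energy on $H$, then $f\circ\phi$ has finite energy on $G$. So $f(\phi(\gamma(m)))$ converges almost surely to a constant. Now apply Lemma~\ref{lem:obstacle} to $H$ and $\gamma'$ with $r=k-1$.
\end{proof}

\subsection{Bounded harmonic functions}

\begin{proof}[Proof of Theorem~\ref{thm:characterisation}]
The intersection property always implies the Liouville property. We show that a Liouville network without the intersection property exists on some infinite connected subgraph of $G$ if and only if $G$ has a $K_\infty$ minor.

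Suppose first that there is such a network. It is transient by Theorem~\ref{thm:knowndet}(a). For a set $A$ of vertices, the event that the walk visits infinitely many vertices of $A$ is shift-invariant. Its probability $\psi(A)$ is therefore $0$ or $1$, whatever the starting point. Changing finitely many elements of $A$ does not change $\psi(A)$. So the value of $\psi$ on the trace of a second walk is a shift-invariant function of that walk, and is almost surely a constant. This constant is $0$, since the intersection property fails.

Thus (A) of Proposition~\ref{prop:clique} holds with $r=0$, when $\gamma$ is the random walk from a fixed vertex. Each $\Phi_{F,n,x}$ is bounded and shift-invariant, so (B) follows from the Liouville property. Hence the subgraph, and so $G$, has a $K_\infty$ minor.

Conversely, suppose that $G$ has a $K_\infty$ minor. Let $\Lambda$ be the graph with layers $V_0,V_1,\ldots$, where $|V_n|=2^n$, in which every vertex of $V_n$ is joined to every vertex of $V_{n+1}$. Then $\Lambda$ is a locally finite minor of $G$. So $G$ has a subgraph $H$ consisting of disjoint finite trees $T_x$, indexed by the vertices of $\Lambda$, together with one edge between $T_x$ and $T_y$ for each edge $xy$ of $\Lambda$. Fix a vertex $b_x$ in each $T_x$. Give conductance $2^{n^2}$ to the edges between layers $n$ and $n+1$, and conductance $\lambda_x$ to the edges of $T_x$.

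As $\lambda_x\to\infty$, a walk started in $T_x$ visits $b_x$ before leaving $T_x$ with probability tending to $1$. The law of the edge by which it leaves tends to the law proportional to conductance. For $x\in V_n$ with $n\ge1$, this limiting law gives mass at most $2^{-2n-1}$ to the edges leading to layer $n-1$. We can therefore choose the $\lambda_x$ so that, for every $x\in V_n$ and every starting point in $T_x$:
\begin{enumerate}[nosep,label=(\roman*)]
\item the walk leaves $T_x$ before visiting $b_x$ with probability at most $2^{-n}$;
\item the law of the index of the next tree visited is within total variation distance $2^{-n}$ of the uniform law on $V_{n+1}$.
\end{enumerate}

The layers are finite, so a walk started below layer $n$ almost surely reaches it. If $h$ is harmonic and $|h|\le1$, then (i), (ii) and optional stopping give
\[
\Bigl|h(v)-2^{-n-1}\sum_{y\in V_{n+1}}h(b_y)\Bigr|\le 2^{2-n}
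\]
for every vertex $v$ below layer $n$. Letting $n\to\infty$ shows that $h$ is constant, so the network is Liouville.

By (ii), the indices of the trees entered after the walk first reaches layer $n$ can be coupled with independent uniform elements of $V_{n+1},V_{n+2},\ldots$, with failure probability at most $2^{1-n}$. Two independent sequences of this kind agree only finitely often, by Borel--Cantelli. So two independent walks almost surely have finite intersection.
\end{proof}

\section{Spanning forests}\label{sec:forests}

\subsection{Connectivity of the wired forest}

An invariantly amenable graph need not be Liouville, so we have no way to check condition (B) for the random walk in advance. Instead we take the trees of the wired uniform spanning forest as obstacles, and use amenability to show that they cannot separate each other.

Let $G$ be a transient graph whose wired uniform spanning forest $\F$ almost surely has only one-ended trees. Orient each tree towards its end, so that every vertex has one outgoing edge. Let $\past(x)$ be the finite set of vertices whose oriented ray passes through $x$, including $x$ itself. If $e$ is an edge from $x$ to a vertex $y\notin\past(x)$, let $\F^e$ be the forest obtained by replacing the outgoing edge of $x$ with $e$. The next lemma is a special case of update tolerance \cite{H16}.

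\begin{lem}\label{lem:update}
If $\mathcal A$ is a set of oriented forests with $\P(\F\in\mathcal A)=0$, then $\P(y\notin\past(x)\text{ and }\F^e\in\mathcal A)=0$.
\end{lem}

\begin{proof}
Take the uniform spanning trees of a wired exhaustion of $G$, oriented towards the wired vertex. By Wilson's algorithm, they converge in law to $\F$ with the orientation above \cite[Section 5]{BLPS}.

Fix a finite set $Z$ with $x\in Z$ and $y\notin Z$, and an edge $e'$ from $x$ to a vertex outside $Z$. Let $\mathcal C(Z,e')$ be the event that $\past(x)=Z$ and that the outgoing edge of $x$ is $e'$. This event depends on finitely many oriented edges. In every large graph of the exhaustion, replacing $e'$ by $e$ is a bijection from the oriented spanning trees in $\mathcal C(Z,e')$ to those in $\mathcal C(Z,e)$. Passing to the limit gives
\[
\P\bigl(\F\in\mathcal C(Z,e'),\ \F^e\in\mathcal B\bigr)=\P\bigl(\F\in\mathcal C(Z,e)\cap\mathcal B\bigr)
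\]
for cylinder events $\mathcal B$, and hence for all events $\mathcal B$. Take $\mathcal B=\mathcal A$ and sum over the countably many pairs $(Z,e')$.
\end{proof}

\begin{prop}[Theorem~\ref{thm:main}, \eqref{iAmen} implies \eqref{iConn}]\label{prop:amenable}
Let $(G,\rho)$ be an infinite, ergodic, invariantly amenable unimodular random rooted graph with $\E[\deg(\rho)]<\infty$. If its wired uniform spanning forest $\F$ is disconnected with positive probability, then $G$ almost surely has a $K_\infty$ minor.
\end{prop}

\begin{proof}
By ergodicity and Theorem~\ref{thm:knowndet}, almost surely $G$ fails the intersection property and is transient. By Theorem~\ref{thm:knownuni}(c), $\F$ has infinitely many trees, all of them one-ended.

Call two distinct trees $T$ and $T'$ of $\F$ \textbf{separated} if there are a finite set $\cS$ of other trees and a finite set $Z\subset V$ such that no path in $G-(Z\cup\bigcup\cS)$ joins $T$ to $T'$. We claim that almost surely no two trees are separated. Suppose that this is false.

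\medskip\noindent\textbf{Step 1: separated trees can be adjacent.}
Let $m\ge1$ be the least integer such that, with positive probability, some separated pair $T,T'$ is at graph distance $m$. Suppose that $m\ge2$. On this event, let $e$ be the first edge of a shortest path from $T$ to $T'$. Orient it from its endpoint $x\notin T$ to its endpoint $y\in T$. The vertex $x$ belongs to neither $T$ nor $T'$, so $\F^e$ is defined.

In $\F^e$ the finite set $\past(x)$ has moved from a third tree into $T$, and no other vertex has changed tree. The two trees are now at distance at most $m-1$. They are still separated, as we see by adding $\past(x)$ to $Z$. Apply Lemma~\ref{lem:update}, conditionally on $G$, to each of the countably many edges. It shows that $\F$ itself has a separated pair at distance at most $m-1$ with positive probability. This contradicts the choice of $m$, so $m=1$.

\medskip\noindent\textbf{Step 2: a cluster with three ends.}
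Declare each tree of $\F$ open or closed, independently and with equal probability. Let $\omega$ be the subgraph of $G$ induced by the vertices of the open trees. Then $(G,\rho,\F,\omega)$ is unimodular. For a vertex $v$ of $\omega$ with cluster $C$, let $B_C(v,k)$ be the ball of radius $k$ around $v$ in the graph $C$. Call $v$ a \textbf{$k$-gate} if $C-B_C(v,k)$ has an infinite component disjoint from the tree of $v$.

By Step 1, with positive probability there is an adjacent separated pair $T,T'$ such that both trees are open and all trees of a witnessing set $\cS$ are closed. Then $T$ and $T'$ lie in one cluster $C$. Choose $v\in T$, and choose $k$ so that $B_C(v,k)$ contains $Z\cap C$. Some infinite component of $C-B_C(v,k)$ meets $T'$. This component avoids $Z\cup\bigcup\cS$, so it is disjoint from $T$. Hence, for some deterministic $k$, there are $k$-gates with positive probability.

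Almost surely, a tree that contains a $k$-gate contains infinitely many. To see this, consider the trees with a finite, non-zero number of $k$-gates, and let each of their vertices share one unit of mass equally among those gates. No vertex sends more than one unit, while each such gate receives infinite mass. The mass transport principle rules this out.

So with positive probability some open tree $T$, lying in a cluster $C$, contains three $k$-gates $v_1,v_2,v_3$ whose balls $B_i=B_C(v_i,k)$ are disjoint. Let $D_i$ be an infinite component of $C-B_i$ disjoint from $T$. For $j\ne i$, the ball $B_j$ is connected, avoids $B_i$ and meets $T$, so it is disjoint from $D_i$. Thus $D_i$ is a component of $C-(B_1\cup B_2\cup B_3)$. It has a neighbour in $B_i$ and none in the other two balls, so $D_1,D_2,D_3$ are distinct. Hence $C$ has at least three ends. This contradicts Theorem~\ref{thm:knownuni}(a), and proves the claim.

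\medskip\noindent\textbf{Step 3: the minor.}
Contract each tree of $\F$ to a vertex, to obtain an infinite graph $H$ that need not be locally finite. By the claim, with $Z=\emptyset$, the graph $H$ stays connected when any finite set of vertices is deleted. We can therefore build a subdivision of $K_\infty$ in $H$ greedily. At each stage, choose an unused vertex, and join it in turn to each earlier branch vertex by a path avoiding all the other vertices used so far. Since the trees are connected, $G$ has a $K_\infty$ minor.
\end{proof}

\subsection{Dimension and expected degrees}

To apply Corollary~\ref{cor:dirichlet} when the degrees are unbounded, we need to change the conductances. The next lemma allows this. It belongs to Gaboriau's theory of $\ell^2$-Betti numbers \cite{Gab02,Gab05}, and we include a proof for completeness.

\begin{lem}\label{lem:dimension}
Let $(G,\rho)$ be an infinite unimodular random rooted graph with $\E[\deg(\rho)]<\infty$, and let $c(uv)=1/\max\{\deg(u),\deg(v)\}$.
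\begin{enumerate}[nosep,label=\textup{(\alph*)}]
\item The space $\HD$ of $G$ almost surely contains only the constants if and only if the same is true of the network $(G,c)$.
\item If item \eqref{iCost} of Theorem~\ref{thm:main} holds, then $\FUSF_G=\WUSF_G$ almost surely.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell^2(E)$ be the space of square-summable antisymmetric functions on oriented edges, normalised so that each $\chi^e=\mathbf 1_e-\mathbf 1_{-e}$ is a unit vector. We consider operators on this space, and closed subspaces of it, that are \textbf{equivariant}: they depend measurably on the possibly marked graph, and respect isomorphisms. For a positive equivariant contraction $A$, put
\[
\Tr(A)=\frac12\,\E\sum_{e^-=\rho}\langle A\chi^e,\chi^e\rangle ,
\]
and let $\dim W$ be the trace of the orthogonal projection onto $W$. This dimension is finite and additive over orthogonal sums, and it vanishes only if $W=0$ almost surely.

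For an equivariant contraction $U$, send mass $\sum_{e^-=u}\sum_{e'^-=v}\langle U\chi^e,\chi^{e'}\rangle^2$ from $u$ to $v$. The mass transport principle gives $\Tr(U^*U)=\Tr(UU^*)$. Now let $A$ be an equivariant contraction that is injective on $W$, and let $U$ be the partial isometry in the polar decomposition of $A$ composed with the projection onto $W$. We obtain
\begin{equation}\label{eq:dim}
\dim\overline{AW}=\dim W .
\end{equation}

(a) Let $\bigstar_c$ be the closure of the set of $\sqrt c\,df$ with $f$ finitely supported. Let $\lozenge_c$ be the closed span of the functions $\theta/\sqrt c$, where $\theta$ is the unit flow around a finite cycle. Define $\bigstar_1$ and $\lozenge_1$ in the same way for unit conductances. The spaces $\bigstar_c$ and $\lozenge_c$ are orthogonal, and the orthogonal complement of their sum consists of the $\sqrt c\,dh$ with $h$ in the space $\HD$ of $(G,c)$.

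Multiplication by $\sqrt c$ is an injective equivariant contraction. It maps $\bigstar_1$ onto a dense subspace of $\bigstar_c$, and $\lozenge_c$ onto a dense subspace of $\lozenge_1$. By \eqref{eq:dim}, the complements of $\bigstar_1\oplus\lozenge_1$ and $\bigstar_c\oplus\lozenge_c$ have the same dimension. This proves (a).

(b) By the transfer current theorem \cite{BLPS}, the probability that $e$ belongs to the wired uniform spanning forest is the diagonal entry at $e$ of the projection onto $\bigstar_1$. So $\dim\bigstar_1=1$ by Theorem~\ref{thm:knownuni}(d).

The space $\lozenge_1^\perp$ consists of gradients. If $\omega$ is a connected spanning percolation, then a gradient that vanishes on $\omega$ vanishes everywhere. So multiplication by $\mathbf 1_\omega$ is injective on $\lozenge_1^\perp$, and \eqref{eq:dim} gives $\dim\lozenge_1^\perp\le\frac12\E[\deg_\omega(\rho)]$. Under \eqref{iCost} we get $\dim\lozenge_1^\perp\le1$, and so $\lozenge_1^\perp=\bigstar_1$ almost surely. Thus $\HD$ contains only the constants, and Theorem~\ref{thm:knowndet}(c) applies.
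\end{proof}

\subsection{Proof of the Dichotomy Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:amenable} shows that \eqref{iAmen} implies \eqref{iConn}. Theorem~\ref{thm:knowndet} gives $\eqref{iConn}\Leftrightarrow\eqref{iInt}\Rightarrow\eqref{iLiou}\Rightarrow\eqref{iDir}\Leftrightarrow\eqref{iUSF}$.

Assume \eqref{iDir}, and let $c$ be the conductances in \eqref{iRec}. By Lemma~\ref{lem:dimension}(a), the space $\HD$ of $(G,c)$ almost surely contains only the constants. Since $c(v)\le1$ for all $v$ and $G$ has no $K_\infty$ minor, Corollary~\ref{cor:dirichlet} shows that $(G,c)$ is recurrent. This is \eqref{iRec}.

If \eqref{iAmen} fails, take the subgraph given by Theorem~\ref{thm:knownuni}(b). It is transient, and $c$ is bounded below on its edges. By Rayleigh monotonicity, $(G,c)$ is transient. So \eqref{iRec} implies \eqref{iAmen}, and items \eqref{iAmen}--\eqref{iInt} are equivalent.

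Next, \eqref{iAmen} implies \eqref{iPerc} by Theorem~\ref{thm:knownuni}(a), and \eqref{iPerc} implies \eqref{iMSF} by Fubini's theorem and Theorem~\ref{thm:knowndet}(d). Under \eqref{iMSF}, the free minimal spanning forest has expected degree $2$. Its union with an independent Bernoulli$(\delta)$ percolation is connected by Theorem~\ref{thm:knowndet}(e), and has expected degree at most $2+\delta\,\E[\deg(\rho)]$. This gives \eqref{iCost}, which implies \eqref{iUSF} by Lemma~\ref{lem:dimension}(b).

Finally, suppose that $G$ has no $K_t$ minor. Under \eqref{iAmen}, hyperfiniteness gives an increasing sequence of percolations with finite clusters whose union is $G$. The clusters of $\rho$ are finite unimodular graphs with no $K_t$ minor, and they converge to $(G,\rho)$. This is \eqref{iBS}.

Conversely, assume \eqref{iBS}. Iterating the separator theorem of Alon, Seymour and Thomas \cite{AST}, for each $\delta>0$ there is $M$ such that any finite graph with no $K_t$ minor can be cut into components of size at most $M$ by removing a proportion at most $\delta$ of its vertices. Mark the removed vertices in the approximating graphs, and pass to a subsequential limit. This gives a unimodular marking of $(G,\rho)$ in which $\rho$ is marked with probability at most $\delta$. Deleting the edges that touch marked vertices leaves a percolation $\omega$ with finite clusters. By mass transport,
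\[
\E[\deg(\rho)-\deg_\omega(\rho)]\le2\,\E\bigl[\deg(\rho)\mathbf 1(\rho\text{ is marked})\bigr].
\]
The right side tends to $0$ with $\delta$, since $\deg(\rho)$ is integrable. This is \eqref{iAmen}.
\end{proof}

\section{Benjamini--Schramm limits}

To deduce Theorem~\ref{thm:limits} from Theorem~\ref{thm:bounded}, we need the limit to be invariantly amenable. A crude bound on expansion is enough. The argument below is in the spirit of \cite{KR}, and we make no attempt to optimise the exponent.

\begin{lem}\label{lem:cut}
For all $D$, $k$ and $t$ there is a constant $C$ with the following property. Let $G$ have degrees at most $D$ and no $k$-fat $K_t$ minor, and let $H$ be a connected subgraph of $G$ with $m$ vertices, $2\le m<\infty$. Then there is a non-empty set $A$ of at most $m/2$ vertices of $H$ such that at most $Cm^{-1/5}|A|$ edges of $H$ leave $A$.
\end{lem}

\begin{proof}
Let $\varphi\le D$ be the minimum, over such sets $A$, of the number of edges of $H$ leaving $A$ divided by $|A|$. Consider the chain on $H$ that crosses each incident edge with probability $1/(2D)$ and otherwise stays where it is. It is symmetric and lazy, and Cheeger's inequality shows that its spectral gap is at least $\varphi^2/(8D^2)$. With $T=\lceil8D^2\varphi^{-2}\log(2m)\rceil$, its transition probabilities therefore satisfy $p_T(x,y)\ge1/(2m)$ for all $x$ and $y$.

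A \textbf{bridge} from $x$ to $y$ is the chain started at $x$, run for $T$ steps and conditioned to finish at $y$. If $x$ and $y$ are independent and uniform, the bridge is at $v$ at time $s$ with probability
\[
\frac1{m^2}\sum_{x,y}\frac{p_s(x,v)\,p_{T-s}(v,y)}{p_T(x,y)}\le\frac2m .
\]
Two independent bridges of this kind come within distance less than $k$ in $G$ with probability at most $2(T+1)^2(D+1)^k/m$.

Choose independent uniform vertices $x_{ij}$ of $H$ for $1\le i,j\le t$. Let $B_i$ be the union over $j\ne i$ of bridges from $x_{ii}$ to $x_{ij}$. For $i<j$, let $P_{ij}$ be a path from $x_{ij}$ to $x_{ji}$ contained in a bridge between them. All bridges are taken conditionally independent given the vertices.

Any two of these sets that must be far apart in a fat minor depend on disjoint families of the $x_{ij}$, and so are independent. There are at most $2t^2$ bridges. Since $G$ has no $k$-fat $K_t$ minor, the union bound gives
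\[
1\le 8t^4(D+1)^k\,\frac{(T+1)^2}{m}.
\]
Hence $\varphi\le C'm^{-1/4}(\log 2m)^{1/2}\le Cm^{-1/5}$, with constants depending only on $D$, $k$ and $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
Let $(G,\rho)$ be the limit of the finite graphs $G_n$, and fix $M$. In $G_n$, repeatedly apply Lemma~\ref{lem:cut} to a component with more than $M$ vertices, and delete the edges leaving $A$. Charge the deleted edges equally to the vertices of $A$.

A vertex is charged at most $Cm^{-1/5}$ when its component has size $m>M$, and that size then drops by at least half. Its total charge is thus at most $C''M^{-1/5}$, where $C''=C\sum_{j\ge0}2^{-j/5}$. So deleting at most $C''M^{-1/5}|V(G_n)|$ edges leaves components of size at most $M$. Passing to subsequential limits and then letting $M\to\infty$ shows that $(G,\rho)$ is invariantly amenable.

Finite graphs are recurrent, so we may condition on $G$ being infinite. By Theorems~\ref{thm:knownuni}(a) and~\ref{thm:knowndet}(c), the space $\HD$ of $G$ then almost surely contains only the constants.

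The sets $B_i$ of a $k$-fat $K_t$ minor can be taken to be finite, so the presence of such a minor can be seen in a finite ball. Hence $G$ almost surely has no $k$-fat $K_t$ minor, and so no $k$-fat $K_\infty$ minor. By Theorem~\ref{thm:bounded}, it is recurrent.
\end{proof}

\section{Open Problems}

\subsection{Vertex extremal length}

Parabolic unimodular planar maps are vertex extremal length parabolic \cite{AHNR}. In particular, all their subtrees and all their bounded degree subgraphs are recurrent. Item \eqref{iRec} of Theorem~\ref{thm:main} gives this only for subgraphs whose vertices have bounded degree in the whole graph.

\begin{question}
Let $(G,\rho)$ be invariantly amenable, with finite expected degree and no $K_\infty$ minor. Is $G$ almost surely vertex extremal length parabolic?
\end{question}

\subsection{The Poisson boundary}

Theorem~\ref{thm:bounded} produces many harmonic functions of finite energy, but does not say that they detect all the bounded ones.

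\begin{question}
Let $G$ be a transient graph of bounded degree that, for some $k$, has no $k$-fat $K_\infty$ minor. Is the invariant $\sigma$-algebra of the random walk generated, up to null sets, by the limits along the walk of the functions in $\HD$?
\end{question}

\end{document}
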